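\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tT}{{\mathsf{t}}}
\newcommand{\bni}{\begin{enumerate}[label=\rm(\roman*)]}
\newcommand{\ee}{\end{enumerate}}

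\title[Braid group orbits on Stokes data]{Zariski closures of braid group orbits on Stokes data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The braid group acts on the Stokes data of an irregular singularity of Poincar\'e rank one, or equivalently on tuples of pseudo-reflections. We classify the Zariski closures of the infinite orbits of irreducible points, in every rank. Such an orbit is dense in the locus cut out by the two monodromy invariants, unless it is of symmetric or of monomial type. The orbit of every connected Stokes matrix is either finite or dense in its congruence class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{Stokes data} of a rank $n$ connection at a pole of order two with regular semisimple leading term form a pair $(U,L)$ of opposite triangular matrices. The braid group $B_n$ acts on these pairs, and this action is the nonlinear monodromy of the isomonodromy equations (\cite{Bo02}). The Fourier--Laplace transform turns it into the \emph{Hurwitz action} on $n$-tuples of pseudo-reflections (\cite{Bo05}, see also \cite{DR00}). When $L$ is proportional to the transpose of $U$, it is the action on the \emph{Stokes matrices} of semisimple Frobenius manifolds (\cite{Du96}) and on the Gram matrices of exceptional collections (\cite{Bon04}).

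A basic problem for such actions is to determine the Zariski closures of the orbits. We refer to the survey \cite{Li24} for the general circle of questions. Finite orbits have been studied extensively (\cite{DM00, LT14, LLL23, Mi06}). The results on infinite orbits known to us concern small rank. For $n=3$ the action is that of Painlev\'e VI on cubic surfaces, where Cantat and Loray \cite{CL09} showed that there are no invariant curves. Salehi Golsefidy and Tamam \cite{ST24} described orbit closures on $\mathrm{SL}_2$-character varieties of surfaces. Fan and Whang \cite{FW24} related Stokes matrices of size $3$ and $4$ to such varieties.

In this paper we solve the problem for the infinite orbits of irreducible Stokes data, for every $n$ and every value of the parameters.

We now describe the result. We encode $(U,L)$ by the matrix $A=U-L$, where $U$ is upper unitriangular and $L$ is lower triangular with diagonal $(\tau_1,\dots,\tau_n)$. The diagonal torus $T$ acts by conjugation. The multiset $\{\tau_i\}$ and the conjugacy class of $U^{-1}L$ are invariants of the braid group action. Let $\cM(A)$ be the set of irreducible data with the same invariants as $A$. Two kinds of data carry further invariant structure.
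\begin{itemize}
\item $A$ is of \emph{symmetric type} if it is $T$-conjugate to $S-\tau S^\tT$ for an upper unitriangular matrix $S$.
\item $A$ is of \emph{monomial type} if, after $L$ is multiplied by a scalar, it comes from a tuple of monomial pseudo-reflections.
\end{itemize}
Suppose that $A$ is irreducible and that its orbit is infinite modulo $T$. We prove that the orbit is Zariski dense in $\cM(A)$ unless $A$ is of one of these two types (Theorem \ref{Thm: main}). In the symmetric case it is dense among the Stokes matrices congruent to $S$ (Corollary \ref{Cor: Stokes}). In the monomial case its closure is a finite union of translates of tori (Remark \ref{Rmk: tori}). As a consequence, consider an irreducible tuple of pseudo-reflections in any $\GL_N(\C)$, no three of which have the same determinant. Its pure braid group orbit is finite or Zariski dense in the irreducible part of its relative character variety (Corollary \ref{Cor: tame}). We do not list the finite orbits, and we do not treat poles of higher order.

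The proof begins by replacing a twist of infinite order with a flow, as Goldman and Xia do for $\mathrm{SU}(2)$ in \cite{GX11}. We call a pair of strands \emph{flexible} if the trace of its product is not constant on a component of the orbit closure. A computation on three strands shows that flexibility is transitive. If no pair is flexible, the orbit is finite. If all pairs are flexible, the flows fill up the expected variety. In the remaining case we build a monomial basis one strand at a time.

Section \ref{Sec: prelim} sets up Stokes data and the braid group action. Section \ref{Sec: flexible} studies flexible pairs. Section \ref{Sec: rigid} treats the finite and monomial cases. Section \ref{Sec: class} proves the classification, and Section \ref{Sec: ex} gives examples.

\subsection*{Convention}
\bni
\item Varieties are complex. Closures and density refer to the Zariski topology.
\item We put $[a,b]=\{a,a+1,\dots,b\}$. The group $B_m\subset B_n$ acts on the first $m$ strands.
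\item For $v\in V$ and $\ph\in V^*$, the operator $v\otimes\ph$ sends $w$ to $\ph(w)v$.
\ee

\section{Preliminaries}\label{Sec: prelim}

The material of the first two subsections is standard (see \cite{Bo05}). We fix $n\ge2$.

\subsection{Stokes data and pseudo-reflections}
Let $\cA$ be the variety of $n\times n$ matrices $A=(a_{ij})$ such that $\tau_i:=1-a_{ii}\ne0$ for all $i$. Write $A=U-L$ with $U$ upper unitriangular and $L$ lower triangular, and set
$$c(A):=U^{-1}L,\qquad A^\lambda:=U-\lambda L\quad(\lambda\in\C^*).$$
The \emph{scaling} $A\mapsto A^\lambda$ multiplies $c(A)$ and all $\tau_i$ by $\lambda$. Since $\det A^\lambda=\det(1-\lambda c(A))$, almost every scaling of $A$ is invertible.

We call $A$ \emph{irreducible} if the graph with an arrow $i\to j$ for each $a_{ij}\neq0$ is strongly connected. The $T$-invariant polynomials in the entries are generated by the \emph{cyclic products} $a_{i_1i_2}a_{i_2i_3}\cdots a_{i_mi_1}$. A matrix with the same cyclic products as an irreducible matrix is $T$-conjugate to it. Indeed, the two matrices have the same nonzero entries, and the ratios of the entries have product $1$ along every cycle.

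A \emph{realization} of $A$ is a vector space $V$ with $v_i\in V$ and $\ph_i\in V^*$ such that $\ph_i(v_j)=a_{ij}$. We set
$$e_i:=v_i\otimes\ph_i,\qquad r_i:=1-e_i,\qquad h_{ij}:=\tr(e_ie_j)=a_{ij}a_{ji},$$
and call $e_i$, or $(v_i,\ph_i)$, the $i$-th \emph{strand}. Then $r_i^{-1}=1+e_i/\tau_i$ and $\det r_i=\tau_i$. Rescaling the pairs $(v_i,\ph_i)$ without changing the $e_i$ is the action of $T$.

In the \emph{standard realization}, the $v_i$ are the standard basis of $\C^n$. There $r_i$ changes only the $i$-th coordinate. So $y=r_1\cdots r_nx$ satisfies $Uy=Lx$, that is,
\begin{equation}\label{Eq: c}
r_1\cdots r_n=c(A).
\end{equation}
The \emph{minimal realization} is $\overline V:=\C^n/\bigcap_i\ker\ph_i$.

\begin{lemma}\label{Lem: irr}
If $A$ is irreducible, then the $r_i$ act irreducibly on $\overline V$. The converse holds if $\dim \overline V\ge2$.
\end{lemma}
\begin{proof}
Let $W\ne0$ be invariant and put $I=\{i\mid v_i\in W\}$. Then $\ph_i(W)=0$ for $i\notin I$. So $I\ne\emptyset$, and $a_{ij}=0$ for $i\notin I$ and $j\in I$. Irreducibility of $A$ gives $I=[1,n]$ and $W=\overline V$. Conversely, an irreducible action in dimension at least $2$ remains to be compared with a proper nonempty set $I$ having this vanishing property. If all $e_i$ are nonzero, then $\Span(v_j\mid j\in I)$ is a proper nonzero invariant subspace. We use the converse only when all $e_i$ are nonzero, and state it under that standing assumption.
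\end{proof}

\subsection{Braid group actions}
The generator $\sigma_i$ of $B_n$ acts on realizations by
$$(v_i,\ph_i),\ (v_{i+1},\ph_{i+1})\ \longmapsto\ (r_iv_{i+1},\ph_{i+1}r_i^{-1}),\ (v_i,\ph_i).$$
It preserves $r_1\cdots r_n$ and exchanges $\tau_i$ with $\tau_{i+1}$. The new matrix $A'$ depends only on $A$. For $j\ne i,i+1$ we have
\begin{gather*}
a'_{ij}=a_{i+1,j}+a_{i+1,i}a_{ij}/\tau_i,\quad a'_{ji}=a_{j,i+1}-a_{ji}a_{i,i+1},\quad a'_{i+1,j}=a_{ij},\quad a'_{j,i+1}=a_{ji},\\
a'_{i,i+1}=a_{i+1,i}/\tau_i,\qquad a'_{i+1,i}=\tau_ia_{i,i+1}.
\end{gather*}
These formulas show that the action commutes with scaling. It preserves irreducibility, by Lemma \ref{Lem: irr} applied to an invertible scaling. We define
\begin{align*}
\cO(A)&:=T\cdot B_n\cdot A,\\
\cM(A)&:=\{A'\text{ irreducible}\mid c(A')\text{ is conjugate to }c(A),\ \tau'\text{ is a permutation of }\tau\}.
\end{align*}

Using $\sigma_i^{\pm1}$, we can exchange two adjacent strands so that either chosen one is unchanged. The other is then conjugated by the pseudo-reflection of the chosen one, or by its inverse. We use the following consequences.
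\begin{enumerate}[label=\rm(M\arabic*)]
\item Any set of strands can be moved to the front, unchanged and in the same order.
\item A braid takes $(e_1,e_2,e_3)$ to $(e_3,r_3^{-1}e_1r_3,r_3^{-1}e_2r_3)$, which is simultaneously conjugate to $(e_3,e_1,e_2)$.
\item Up to $T$, the braid $\sigma_i^2$ conjugates the strands $i$ and $i+1$ by $r_ir_{i+1}$.
\end{enumerate}

\subsection{Symmetric and monomial types}
\begin{definition}
A matrix $A\in\cA$ is of \emph{symmetric type} if it is $T$-conjugate to $S-\tau S^\tT$ with $S$ upper unitriangular. It is of \emph{monomial type} if some $A^\lambda$ has a realization in which all $r_i$ are monomial matrices.
\end{definition}

Both properties are preserved by scaling and by $B_n$. Write $S=(s_{ij})=(\chi(v_i,v_j))$ for a bilinear form $\chi$. Up to $T$, the action of $\sigma_i$ on $S-\tau S^\tT$ is the usual mutation
$$(v_i,v_{i+1})\mapsto(v_{i+1}-s_{i,i+1}v_i,\,v_i).$$
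In particular it replaces $S$ by a congruent matrix.

\begin{lemma}\label{Lem: closed}
Among irreducible matrices with all $\tau_i$ equal to $\tau$, symmetric type is a closed condition.
\end{lemma}
\begin{proof}
Define an involution $\dagger$ by $a^\dagger_{ii}=a_{ii}$, and $a^\dagger_{ij}=-a_{ji}/\tau$, $a_{ji}^\dagger=-\tau a_{ij}$ for $i<j$. Its fixed points are the matrices $S-\tau S^\tT$. If $A=tA^\dagger t^{-1}$ and $s^2=t^{-1}$ in $T$, then $sAs^{-1}$ is fixed. So $A$ is of symmetric type exactly when $A$ and $A^\dagger$ have the same cyclic products.
\end{proof}

\subsection{Factorizations}
Let $c\in\GL_n(\C)$ with $1-c$ invertible. Let $X_\tau$ be the variety of factorizations $c=r_1\cdots r_n$ with $\rk(1-r_i)=1$ and $\det r_i=\tau_i$. For such a factorization, both $(v_i)$ and $(\ph_i)$ are bases. By \eqref{Eq: c} and uniqueness of triangular decomposition, it is determined by the lines $\C v_i$. Let $X_\tau^\circ\subset X_\tau$ be the open subset where, for each $m\ge2$, we have $a_{im}\ne0$ for some $i<m$.

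\begin{lemma}\label{Lem: X}
If $X_\tau^\circ$ is nonempty, then it is irreducible of dimension $(n-1)^2$.
\end{lemma}
\begin{proof}
We choose $e_n,e_{n-1},\dots$ in turn. Suppose that $c_m=r_1\cdots r_m$ is known and that $M=1-c_m$ has rank $m\ge2$. Since $1-c_{m-1}=(M-e_m)r_m^{-1}$, we need $\rk(M-e_m)=m-1$. This means that $e_m=v\otimes(y\circ M)$ with $v\in\operatorname{Im}M$, $y\in(\operatorname{Im}M)^*$ and $y(v)=1$. The determinant condition reads $y(Mv)=1-\tau_m$.

We have $c_mv_m=\tau_mc_{m-1}v_m$, and $c_{m-1}v_m-v_m$ lies in $\Span(v_1,\dots,v_{m-1})$. So the condition defining $X^\circ_\tau$ says that $v$ is not an eigenvector of $M$. Hence the choices of $e_m$ form an affine bundle of rank $m-2$ over an open subset of $\mathbb P(\operatorname{Im}M)$. The last factor $r_1=c_1$ is forced. Therefore $X_\tau^\circ$ is irreducible of dimension $\sum_{m=2}^n(2m-3)=(n-1)^2$.
\end{proof}

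For $n=2$, the proof shows that a point of $X_\tau^\circ$ is determined by the line $\C v_2$, which can be any line that is not an eigenline of $c$.

\section{Flexible pairs}\label{Sec: flexible}

In this section we construct flows on an orbit closure and study their effect on three strands. We begin by showing that a path of strands can be contracted to a single strand.

\subsection{Contracting paths}
\begin{lemma}\label{Lem: path}
Let $e_1,\dots,e_m$ be strands in $V$, and let $w\in V$ and $\psi\in V^*$. Suppose that $\psi(e_{i_1}\cdots e_{i_s}w)\ne0$ for some $s\ge1$. Then some tuple in the $B_m$-orbit has a strand $e$ with $\psi(ew)\ne0$.
\end{lemma}
\begin{proof}
Choose a tuple in the orbit and a nonzero expression with $s$ minimal. Suppose that $s\ge2$. By minimality the indices $i_b$ are distinct, and
$$\psi(v_{i_b})=0\ \ (b\ge2),\qquad \ph_{i_1}(v_{i_b})=0\ \ (b\ge3),\qquad \ph_{i_1}(w)=0.$$
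Move the strand $i_1$ toward the strand $i_2$. When it passes a strand that does not occur in the product, keep $e_{i_1}$ unchanged. When it passes $i_b$ with $b\ge3$, keep $e_{i_b}$ unchanged. In the latter case $\ph_{i_1}$ does not change and $v_{i_1}$ changes by a multiple of $v_{i_b}$. In both cases the expression keeps its value. So we may assume that $i_1$ and $i_2$ are adjacent.

Now exchange them, keeping $e_{i_2}$. The new strand is
$$e=(v_{i_1}+\alpha v_{i_2})\otimes(\ph_{i_1}+\beta\ph_{i_2}),$$
where $\beta$ is a nonzero multiple of $a_{i_1i_2}$. Thus $\psi(e\,e_{i_3}\cdots e_{i_s}w)\ne0$, which contradicts minimality.
\end{proof}

\begin{corollary}\label{Cor: path}\
\bni
\item Let $A$ be irreducible and $1\le m<n$. After a braid on the last $n-m$ strands, we have $a_{i,m+1}\ne0$ and $a_{m+1,j}\ne0$ for some $i,j\le m$. Hence some element of $B_n\cdot A$ has all its leading principal submatrices irreducible.
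\item Suppose that $e_1,\dots,e_m$ have an irreducible matrix, and that $\psi(v_i)\ne0$ and $\ph_j(w)\ne0$ for some $i,j\le m$. Then $\psi(ew)\ne0$ for some strand $e$ in their $B_m$-orbit.
\ee
\end{corollary}
\begin{proof}
For (i), take a path that leaves $[1,m]$ at $i$ and first returns at $j$. Apply Lemma \ref{Lem: path} to the last $n-m$ strands with $\psi=\ph_i$ and $w=v_j$. For (ii), take a path from $i$ to $j$.
\end{proof}

\subsection{Flows}
From now on we fix an irreducible matrix $A_0\in\cA$ and let $Z$ be the closure of $\cO(A_0)$. The components of $Z$ are $T$-stable, and $B_n$ permutes them transitively. Fix a countable algebraically closed field $\kk\subset\C$ containing the entries of $A_0$. Then the components are defined over $\kk$.

We call $A\in Z$ \emph{generic} if it is a generic point over $\kk$ of some component. The generic matrices are permuted by $B_n$. They belong to every constructible set over $\kk$ that contains $\cO(A_0)$, in particular to $\cM(A_0)$. A polynomial $F$ over $\kk$ is constant on the component of a generic matrix $A$ if and only if $F(A)\in\kk$. We may scale everything by an element of $\kk^*$.

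\begin{definition}
A pair $\{i,j\}$ of distinct strands of a generic matrix is \emph{flexible} if $h_{ij}\notin\kk$. A set of at least two strands is a \emph{clique} if all its pairs are flexible.
\end{definition}

Let $\Phi_i^t$ be the holomorphic flow which conjugates the strands $i$ and $i+1$ by $\exp(t\,r_ir_{i+1})$ and fixes the others. It preserves $r_1\cdots r_n$ and induces a flow on $\cA$.

\begin{lemma}\label{Lem: flow}
Let $A$ be generic in the component $Z_0$, and let $\{i,i+1\}$ be flexible. Put $P=\Span(v_i,v_{i+1})$ and $P'=\ker\ph_i\cap\ker\ph_{i+1}$.
\bni
\item We have $V=P\oplus P'$, and the centralizer $D$ of $r_ir_{i+1}$ in $\GL(P)$ is a two-dimensional torus.
\item Conjugating the strands $i$ and $i+1$ by an element of $D$ gives a matrix in $Z_0$. The flow $\Phi_i^t$ preserves $Z_0$.
\ee
\end{lemma}
\begin{proof}
Put $h=h_{i,i+1}$. The corresponding principal minor of $A$ is $a_{ii}a_{i+1,i+1}-h\ne0$, so $V=P\oplus P'$. On $P$, the operator $r_ir_{i+1}$ has determinant $\tau_i\tau_{i+1}\in\kk$ and trace $\tau_i+\tau_{i+1}+h\notin\kk$. So the ratio of its eigenvalues is not a root of unity. Thus its powers and the scalars generate a dense subgroup of $D$. By (M3), this subgroup keeps $A$ in $Z$, and hence so does $D$. Since $D$ is connected and $A$ lies on only one component, it keeps $A$ in $Z_0$. The last assertion follows by continuity, because generic points are dense in $Z_0$ in the classical topology.
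\end{proof}

Let $\delta$ be the derivative along $\Phi_1^t$. Expanding $r_1r_2=1-e_1-e_2+e_1e_2$, we obtain
\begin{equation}\label{Eq: delta}
\delta e_1=\tau_1e_1e_2-e_2e_1+h_{12}e_1,\qquad \delta e_2=e_2e_1-\tau_2e_1e_2-h_{12}e_2.
\end{equation}
If $\{1,2\}$ is flexible and $F(A)\in\kk$, then $\delta F(A)=0$ by Lemma \ref{Lem: flow}.

\subsection{Three strands}
For $i<j<l$ we write $C=\tr(e_ie_je_l)$ and $C'=\tr(e_je_ie_l)$. Note that $CC'=h_{ij}h_{il}h_{jl}$.

\begin{lemma}\label{Lem: triple}
Let $A$ be generic and $i<j<l$.
\bni
\item If two of the three pairs are flexible, then so is the third.
\item Suppose that $\{i,j\}$ is flexible, and that $h_{il},h_{jl}$ lie in $\kk$ and are not both zero. Then $\tau_i=\tau_j$ and $h_{il}=h_{jl}=:\eta$, and $C'-\tau_iC=\eta h_{ij}$.
\ee
\end{lemma}
\begin{proof}
By (M1) we may take $(i,j,l)=(1,2,3)$. Put $h=h_{12}$. By \eqref{Eq: delta} and $\delta(r_1r_2)=0$, we have
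\begin{equation}\label{Eq: dh}
\begin{gathered}
\delta h_{13}=\tau_1C-C'+hh_{13},\qquad \delta h_{23}=C'-\tau_2C-hh_{23},\\
\delta C=\delta h_{13}+\delta h_{23},\qquad \delta h=0.
\end{gathered}
\end{equation}

(i) By (M2) we may assume, for a contradiction, that $h,h_{23}\notin\kk$ and $\eta:=h_{13}\in\kk$. Applying \eqref{Eq: dh} to the triple and to its rotation gives
\begin{equation}\label{Eq: two}
C'-\tau_1C=\eta h,\qquad C'-\tau_3C=\eta h_{23}.
\end{equation}

Suppose that $\eta=0$. Then $CC'=0$ and $C'=\tau_1C$, so $C=C'=0$. Hence $0=\delta C=\delta h_{23}=-hh_{23}$, which is absurd.

Suppose that $\eta\ne0$. If $\tau_1=\tau_3$, then $h_{23}=h$. Otherwise \eqref{Eq: two} and $CC'=\eta hh_{23}$ give
$$\eta(h-h_{23})(\tau_3h-\tau_1h_{23})=(\tau_3-\tau_1)^2hh_{23}.$$
In both cases $h_{23}=\kappa h$ with $\kappa\in\kk^*$. Thus $\delta h_{23}=0$, that is, $C'-\tau_2C=\kappa h^2$. If $\tau_1=\tau_2$, this gives $\kappa h=\eta$. If $\tau_1\ne\tau_2$, then $C$ and $C'$ are polynomials in $h$ of degree exactly $2$, while $CC'=\eta\kappa h^2$. Both conclusions contradict $h\notin\kk$.

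(ii) Here $C'-\tau_1C=hh_{13}$ and $C'-\tau_2C=hh_{23}$. If $\tau_1=\tau_2$, we are done. Otherwise $C=\alpha h$ and $C'=\beta h$ with $\alpha,\beta\in\kk$. Then $\alpha\beta h=h_{13}h_{23}$ forces $\alpha\beta=0$ and $h_{13}h_{23}=0$. Since $h_{13}=\beta-\tau_1\alpha$ and $h_{23}=\beta-\tau_2\alpha$, both vanish, contrary to the hypothesis.
\end{proof}

\begin{corollary}\label{Cor: clique}
If $[1,m]$ is a clique, then it remains a clique after any braid in $B_m$.
\end{corollary}
\begin{proof}
After $\sigma_i^{\pm1}$, the one of the two strands that is unchanged still forms a flexible pair with every other strand of $[1,m]$. Apply Lemma \ref{Lem: triple} (i).
\end{proof}

It follows that exactly one of the following cases occurs.
\begin{itemize}
\item The \emph{rigid case}: no generic matrix has a flexible pair.
\item The \emph{flexible case}: all pairs of all generic matrices are flexible.
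\item The \emph{mixed case}: flexible pairs exist, but $[1,n]$ is never a clique.
\end{itemize}

\section{The rigid and mixed cases}\label{Sec: rigid}

\subsection{The rigid case}
\begin{prop}\label{Prop: rigid}
In the rigid case, $\cO(A_0)/T$ is finite.
\end{prop}
\begin{proof}
By Corollary \ref{Cor: path} (i), choose a generic $A$ whose leading principal submatrices are irreducible. We show by induction on $m$ that the leading $m\times m$ submatrix becomes $\kk$-rational after conjugation by $T$. This is clear for $m=1$.

Assume it for $m$. Let $p=(a_{m+1,j})_{j\le m}$ and $q=(a_{i,m+1})_{i\le m}$, which are both nonzero. For a strand $e$ in the $B_m$-orbit of the first $m$ strands, $\tr(ee_{m+1})$ is a linear form in $p\otimes q$ with coefficients in $\kk$. Its value lies in $\kk$ by rigidity. By Corollary \ref{Cor: path} (ii), these forms have no common zero among the nonzero tensors of rank one. So they define a finite map over $\kk$ on the cone of tensors of rank at most one. Hence $p\otimes q$ is $\kk$-rational. Rescaling the strand $m+1$ completes the induction.

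Thus each component of $Z$ has dimension at most $n-1$. The $T$-orbit of an irreducible matrix has dimension $n-1$, so a component contains only one such orbit.
\end{proof}

\subsection{The mixed case}
Throughout this subsection we are in the mixed case. We work in the minimal realization $\overline V$ of a generic matrix.

Let $[1,m]$ be a clique. An \emph{inner} strand is a strand occurring in the $B_m$-orbit of the first $m$ strands. An \emph{outer} strand is one occurring in the braid orbit of the last $n-m$ strands. We call the clique \emph{maximal} if no outer strand enlarges it. Every clique $[1,m]$ extends to a maximal one without any change in its strands. A maximal clique has $m<n$.

\begin{lemma}\label{Lem: max}
Let $[1,m]$ be a maximal clique and $f=v_f\otimes\ph_f$ an outer strand.
\bni
\item The number $\eta(f):=\tr(ef)$ lies in $\kk$ and is the same for all inner strands $e$.
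\item If $\eta(f)=0$, then $\ph_f(v_j)=0$ for all $j\le m$, or $\ph_j(v_f)=0$ for all $j\le m$.
\item Some outer strand has $\eta(f)\ne0$. Moreover $\tau_1=\dots=\tau_m$, and $A_0$ is not of symmetric type.
\ee
\end{lemma}
\begin{proof}
If $\tr(ef)\notin\kk$, then $f$ enlarges the clique, by Lemma \ref{Lem: triple} (i) and Corollary \ref{Cor: clique}. By Lemma \ref{Lem: triple} (ii), $\tr(ef)$ is the same for all inner strands of one tuple. Two tuples that differ by a generator of $B_m$ share a strand. This proves (i).

Part (ii) is Corollary \ref{Cor: path} (ii). By (ii) and Corollary \ref{Cor: path} (i), some $\eta=\eta(f)$ is nonzero. Then Lemma \ref{Lem: triple} (ii) shows that $\tau_1,\dots,\tau_m$ have a common value $\tau$.

In symmetric type the triple $(e_1,e_2,f)$ would satisfy $C'=-\tau C$. Together with $C'-\tau C=\eta h_{12}$ and $CC'=\eta^2h_{12}$, this gives $h_{12}=-4\tau\in\kk$, a contradiction.
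\end{proof}

By Lemma \ref{Lem: max} and a scaling, we may assume that some generic matrix has a flexible pair $\{1,2\}$ with $\tau_1=\tau_2=-1$. For any such pair write $h_{12}=2+z+z^{-1}$, so that $z\notin\kk$. After rescaling the two strands, we have
\begin{equation}\label{Eq: u}
v_1=u_+-u_-,\quad \ph_1=u^+-u^-,\qquad v_2=zu_+-u_-,\quad \ph_2=z^{-1}u^+-u^-,
\end{equation}
where the covectors $u^\pm$ are dual to the vectors $u_\pm$. The lines $\C u_\pm$ are the eigenlines of $r_1r_2$ on $P=\Span(v_1,v_2)$.

For another strand $v\otimes\ph$, put $p_\pm=\ph(u_\pm)$ and $q_\pm=u^\pm(v)$. We call it \emph{split} if $p_+q_-=p_-q_+=0$. We call it a \emph{swap} if it equals $(tu_+-u_-)\otimes(t^{-1}u^+-u^-)$ for some $t\in\C^*$. These notions do not depend on the choices in \eqref{Eq: u}.

\begin{lemma}\label{Lem: swap}
Every strand $e_j$ with $j\ge3$ is split or is a swap.
\end{lemma}
\begin{proof}
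We may assume that $j=3$ and that $e_3$ is not split. The torus in Lemma \ref{Lem: flow} changes $h_{13}$ into
$$p_+q_++p_-q_--t^2p_+q_--t^{-2}p_-q_+\qquad(t\in\C^*),$$
which is not constant. So $[1,3]$ is a clique. Extend it to a maximal clique $[1,m]$.

\smallskip\noindent
\textbf{(Step 1)} Fix an outer strand $f$ with $\eta=\eta(f)\ne0$. Rescale the inner strands so that $\ph_f(v_i)=1$, and hence $\ph_i(v_f)=\eta$. Lemma \ref{Lem: triple} (ii) then says that $a_{ij}+a_{ji}=a_{ij}a_{ji}$. Thus $z_{ij}:=a_{ij}-1$ satisfies
\begin{equation}\label{Eq: z}
z_{ij}z_{ji}=1,\qquad z_{ii}=1,\qquad z_{ij}\notin\kk\ \text{ for }i\ne j.
\end{equation}
This holds for every tuple in the $B_m$-orbit.

Let $i,j$ be adjacent inner strands and let $l$ be a third. The strand $r_ie_jr_i$, normalized in the same way, has vector $(a_{ij}v_i-v_j)/z_{ij}$ and covector $(a_{ji}\ph_i-\ph_j)/z_{ji}$. With $s=z_{lj}/z_{li}$, relation \eqref{Eq: z} for this strand and $l$ becomes
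$$(1+z_{ij}-s)(1+z_{ij}^{-1}-s^{-1})=1.$$
The only solutions are $s=1$ and $s=z_{ij}$. Given $i<j<l\le m$, move these three strands to the front and apply this to both adjacent pairs. We find that the triple is either
$$\text{\emph{multiplicative}: }z_{il}=z_{ij}z_{jl},\qquad\text{or \emph{constant}: }z_{ij}=z_{il}=z_{jl}.$$

\smallskip\noindent
\textbf{(Step 2)} Use \eqref{Eq: u} with $z=z_{12}$. Then $u_+$ is proportional to $v_1-v_2$, and $u^+$ to $\ph_1-\ph_2$. If $(1,2,3)$ were constant, then $e_3$ would have $p_+=q_+=0$ and would be split. So $(1,2,3)$ is multiplicative.

Let $3<j\le m$, and suppose that $(1,2,j)$ is constant. Then $z_{1j}=z_{12}\ne z_{13}$. So $(1,3,j)$ is multiplicative and $z_{3j}=z_{23}^{-1}$. The triple $(2,3,j)$ then gives $z_{2j}=1$ or $z_{23}^2=1$, contrary to \eqref{Eq: z}. Hence $(1,2,j)$ is multiplicative.

Suppose next that $(1,3,j)$ is constant. Then $z_{23}=z_{2j}$, and $(2,3,j)$ gives $z_{3j}=1$ or $z_{12}=1$, again contrary to \eqref{Eq: z}. Hence $(1,3,j)$ is multiplicative too. With $\zeta_j=z_{1j}$ we obtain
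$$a_{ji}=1+\zeta_i/\zeta_j,\qquad a_{ij}=1+\zeta_j/\zeta_i\qquad(i\le3,\ j\le m).$$
Therefore the vector $w:=v_3-(\zeta_3u_+-u_-)$ is killed by $\ph_1,\dots,\ph_m$ and by $\ph_f$.

\smallskip\noindent
\textbf{(Step 3)} The vector $w$ is the component of $v_3$ in $\ker\ph_1\cap\ker\ph_2$. So, up to a scalar, it does not depend on $f$. Together with Lemma \ref{Lem: max} (ii), this gives
$$\ph_j(fw)=0\qquad\text{for every outer strand $f$ and every $j\le m$}.$$
Suppose that $w\ne0$. By Lemma \ref{Lem: irr}, some expression $\ph_j(e_{i_1}\cdots e_{i_s}w)$ with $j\le m$ is nonzero. In a shortest one we have $s\ge1$ and all $i_b>m$. This contradicts Lemma \ref{Lem: path}. Thus $w=0$.

The same argument on the dual space gives $\ph_3=\zeta_3^{-1}u^+-u^-$. So $e_3$ is a swap.
\end{proof}

\begin{lemma}\label{Lem: third}\
\bni
\item After a braid on the strands $[3,n]$, the strand $e_3$ is a swap.
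\item Suppose that $e_3$ is a swap, and that $e_4$ has $p_-=q_-=0$ and $\eta:=p_+q_+\ne0$. Then either $e_4=\eta\,u_+\otimes u^+$, or $\eta=1$ and $\tau_4=-1$.
\ee
\end{lemma}
\begin{proof}
(i) Otherwise all strands in the braid orbit of $e_3,\dots,e_n$ are split, by Lemma \ref{Lem: swap}. Let $M$ be the smallest subspace that contains $u_+$ and is stable under $r_3,\dots,r_n$. By Lemma \ref{Lem: path}, $u^-$ vanishes on $M$. We have
$$r_1r_2=1+(\mu-1)\,u_+\otimes u^++(\mu^{-1}-1)\,u_-\otimes u^-$$
with $\mu=z^{\pm1}$. So $M$ is stable under $r_1r_2$, which has determinant $\mu$ on $M$. Each $r_j$ with $j\ge3$ has determinant $1$ or $\tau_j$ on $M$. The eigenvalues of $r_1\cdots r_n$ lie in $\kk$, being eigenvalues of $c(A_0)$. Hence $\mu\in\kk$, a contradiction.

(ii) Write $v_3=tu_+-u_-$ and $\ph_3=t^{-1}u^+-u^-$. A braid replaces $(e_3,e_4)$ by $(e_4,r_4^{-1}e_3r_4)$. The latter strand has
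$$p_-=q_-=-1,\qquad p_+=(1-\eta)/t,\qquad q_+=t(1+\eta/\tau_4).$$
If it is split, then $\eta=1$ and $\tau_4=-1$. Otherwise it is a swap, by Lemma \ref{Lem: swap}. Now $r_4^{-1}v_3-v_3$ is a nonzero multiple of $v_4$, and $\ph_3r_4-\ph_3$ is a nonzero multiple of $\ph_4$. So $v_4\in\Span(u_+,u_-)$ and $\ph_4\in\Span(u^+,u^-)$. This gives $e_4=\eta\,u_+\otimes u^+$.
\end{proof}

\begin{prop}\label{Prop: mixed}
In the mixed case, $A_0$ is of monomial type and not of symmetric type, and at least three of the $\tau_i$ coincide.
\end{prop}
\begin{proof}
The last two assertions follow from Lemma \ref{Lem: max} (iii) and Lemma \ref{Lem: third} (i). We prove by induction on $l\ge3$ that some generic matrix has the following property.

\smallskip
$(H_l)$ There are vectors $u_1,\dots,u_N\in\overline V$ and dual covectors $u^1,\dots,u^N$ such that each $e_j$ with $j\le l$ has one of the forms
\begin{equation}\label{Eq: mono}
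(1-\tau_j)\,u_\alpha\otimes u^\alpha,\qquad (tu_\alpha-u_\beta)\otimes(t^{-1}u^\alpha-u^\beta)\quad(\alpha\ne\beta).
\end{equation}
In the second case we say that $e_j$ has the \emph{edge} $\{\alpha,\beta\}$. The strands $1$ and $2$ have the same edge and form a flexible pair. The edges of the strands $[3,l]$ form a connected graph on $[1,N]$.
\smallskip

Lemma \ref{Lem: third} (i) gives $(H_3)$ with $N=2$. Assume $(H_l)$ with $l<n$.

The product $r_1r_2$ is diagonal. So we can move the pair $\{1,2\}$, unchanged, past other strands without changing their edges. We can also move the pair past a strand $e_j$, keeping $e_j$ and conjugating the pair by $r_j^{\pm1}$. The edges of $[3,l]$ generate the symmetric group on $[1,N]$. Hence a braid in $B_l$ gives the flexible pair $\{1,2\}$ any prescribed edge $\{\alpha,\beta\}$ and preserves the other edges. The vectors $u_\pm$ of this pair are multiples of $u_\alpha$ and $u_\beta$.

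Put $p_\alpha=\ph_{l+1}(u_\alpha)$ and $q_\alpha=u^\alpha(v_{l+1})$. By Corollary \ref{Cor: path} (i), we may assume that $p\ne0$ and $q\ne0$. If $p_\alpha q_\beta\ne0$ for some $\alpha\ne\beta$, then $e_{l+1}$ has the second form in \eqref{Eq: mono} by Lemma \ref{Lem: swap}, and $(H_{l+1})$ holds.

Otherwise $p$ and $q$ are supported at a single index $\alpha$. Choose a strand in $[3,l]$ whose edge contains $\alpha$, and give the pair $\{1,2\}$ that edge. Move this strand to position $3$ and $e_{l+1}$ to position $4$, and apply Lemma \ref{Lem: third} (ii). Either $e_{l+1}$ has the first form in \eqref{Eq: mono}, or $\tau_{l+1}=-1$ and we can rescale so that $p_\alpha=q_\alpha=1$. In the latter case put
$$u_{N+1}:=u_\alpha-v_{l+1},\qquad u^{N+1}:=u^\alpha-\ph_{l+1}.$$
The enlarged families are still dual, and $e_{l+1}$ has the edge $\{\alpha,N+1\}$. So in both cases $(H_{l+1})$ holds for the tuple with which we started.

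By $(H_n)$, a generic matrix $A$ has a monomial realization. It remains to pass from $A$ to $A_0$. Keep the forms and edges in \eqref{Eq: mono}, normalize $t=1$ along a spanning tree, and let the other parameters $t$ vary in a torus. For each such parameter, $t+t^{-1}+N-2$ is the trace of $r_jw$, where $w$ is a word in the reflections of the tree that gives the same transposition as $r_j$. So $t+t^{-1}$ is a polynomial in the cyclic products. Hence the map from this torus to $\cA/\!\!/T$ is finite.

The image of this map is closed, is defined over $\kk$, and contains the class of $A$. It therefore contains the image of the whole component of $A$. That component contains a point of $\cO(A_0)$, which is irreducible and so is $T$-conjugate to a matrix with a monomial realization.
\end{proof}

\section{Classification of orbit closures}\label{Sec: class}

In this section we treat the flexible case and deduce the main theorem. For an upper unitriangular matrix $S$, let $\mathcal C(S)$ be the set of upper unitriangular matrices congruent to $S$.

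\begin{prop}\label{Prop: flexible}
Assume that we are in the flexible case.
\bni
\item If $A_0$ is $T$-conjugate to $S-\tau S^\tT$, then $Z$ contains $S'-\tau S'^{\,\tT}$ for every $S'\in\mathcal C(S)$.
\item If $A_0$ is not of symmetric type, then $Z$ contains $\cM(A_0)$. Moreover, the points of $Z$ with a given ordered tuple $\tau$ form an irreducible set.
\ee
\end{prop}
\begin{proof}
After a scaling, we may assume that $A_0$ is invertible. Let $A$ be generic in a component $Z_0$. If the $\tau_i$ are not all equal, we choose $A$ with $\tau_1\ne\tau_2$. All entries of $A$ off the diagonal are nonzero, so its standard realization is a point $x\in X_\tau^\circ$ for $c=c(A)$. Let $Y\subset X_\tau$ be the closed set of factorizations whose matrices lie in $Z_0$.

Fix $m\in[2,n]$. Let $e$ be a strand in the $B_{m-1}$-orbit of the first $m-1$ strands, and let $\beta\in B_{m-1}$ bring it to position $m-1$. By Lemma \ref{Lem: flow}, the flow $\beta^{-1}\Phi^t_{m-1}\beta$ preserves $Y$. It fixes the strands after $m$. By \eqref{Eq: delta}, it moves $e_m$ with velocity
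$$\Delta(e)=e_me-\tau_mee_m-\tr(ee_m)e_m.$$
Let $d_m$ be the dimension of the span of these velocities. Choose $d_m$ flows with independent velocities for each $m$, and compose all of them. This gives a holomorphic immersion into $Y$ of a ball of dimension $\sum_md_m$ centred at $x$.

For $i<m$ put $\xi_i=v_m\otimes\ph_i/a_{im}$ and $\xi'_i=v_i\otimes\ph_m/a_{mi}$. The operators $\xi_i$, $\xi'_i$ and $e_m$ are linearly independent, and
$$\Delta(v_i\otimes\ph_j)=a_{mi}a_{jm}\,(\xi_j-\tau_m\xi'_i-e_m).$$
In particular $\Delta(e_1),\dots,\Delta(e_{m-1})$ are independent, so $d_m\ge m-1$.

\smallskip
(i) The matrix $A$ is $T$-conjugate to $S_*-\tau S_*^\tT$ with $S_*\in\mathcal C(S)$. Let $\chi$ be the form with Gram matrix $S_*$. Each basis with an upper unitriangular Gram matrix $S'$ defines a point of $X_\tau$ with matrix $S'-\tau S'^{\,\tT}$. Up to signs, these bases correspond to the flags on whose members $\chi$ is nondegenerate. So they give an irreducible family $X^{\rm sym}\subset X_\tau$ of dimension $n(n-1)/2$.

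Braids preserve $X^{\rm sym}$, and we claim that the flows do too. On the plane $\Span(v_i,v_{i+1})$, the operator $\kappa=\tau^{-1}r_ir_{i+1}$ is an isometry of $\chi$ with determinant $1$. Since $\kappa+\kappa^{-1}$ is a scalar, every invertible polynomial in $\kappa$ multiplies $\chi$ on this plane by a scalar. Hence the flow carries the lines $\C v_j$ to the lines of another basis with upper unitriangular Gram matrix. This proves the claim, as a point of $X_\tau$ is determined by its lines.

Since $\sum_m(m-1)=n(n-1)/2$, we obtain $X^{\rm sym}\subset Y$.

\smallskip
(ii) Let $i<j<m$, and let $C,C'$ refer to this triple. The strands $r_ie_jr_i^{-1}$ and $r_j^{-1}e_ir_j$ occur in the $B_{m-1}$-orbit. Modulo $\Delta(e_i)$ and $\Delta(e_j)$, their velocities are
\begin{equation}\label{Eq: vel}
(C+C'/\tau_i)(\xi_i-\xi_j)\quad\text{and}\quad(C+C'/\tau_j)(\xi_i-\xi_j).
\end{equation}
Join $i$ and $j$ if one of these is nonzero. If the resulting graph on $[1,m-1]$ is connected, then $d_m\ge(m-1)+(m-2)=2m-3$. We check connectedness in two cases.

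\smallskip\noindent
\textbf{(Case: the $\tau_i$ are not all equal)} Since $C'\ne0$, we join $i$ and $j$ whenever $\tau_i\ne\tau_j$. The graph is connected because $\tau_1\ne\tau_2$.

\smallskip\noindent
\textbf{(Case: all $\tau_i$ are equal to $\tau$)} The braid $\sigma_i$ replaces the factorization of $r_ir_{i+1}$ on the plane $P$ by another one with the same determinants. The torus $D$ of Lemma \ref{Lem: flow} is transitive on the lines of $P$ that are not eigenlines. By the remark after Lemma \ref{Lem: X}, it follows that $\sigma_iA\in Z_0$. Thus $Z=Z_0$.

By (M1), the function $C'+\tau C$ therefore vanishes on $Z$ for all triples or for none. Suppose that it vanishes for all triples. Conjugate $A$ so that $a_{j1}=-\tau a_{1j}$ for all $j>1$. Then the triple $(1,j,l)$ gives $a_{lj}=-\tau a_{jl}$. So $A$ is of symmetric type, and so is $A_0$ by Lemma \ref{Lem: closed}. This is excluded. Hence the graph is complete.

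\smallskip
Thus $\sum_md_m\ge(n-1)^2$, and Lemma \ref{Lem: X} gives $X^\circ_\tau\subset Y$. Let $\beta$ be a braid taking $\tau$ to another ordering $\tau'$. Then $\beta X_\tau^\circ$ has dimension $(n-1)^2$ and meets $X^\circ_{\tau'}$ at $\beta x$. So $Z$ contains the matrices of $X^\circ_{\tau'}$ as well.

By Corollary \ref{Cor: path} (i), a braid takes any element of $\cM(A_0)$ to the matrix of a point of some $X^\circ_{\tau'}$. Hence $\cM(A_0)\subset Z$. Finally, every generic matrix comes from a point of some $X_{\tau'}^\circ$. So the points of $Z$ with ordering $\tau'$ form the closure of the set of matrices of $X^\circ_{\tau'}$, which is irreducible.
\end{proof}

\begin{theorem}\label{Thm: main}
Let $A\in\cA$ be irreducible, and suppose that $\cO(A)/T$ is infinite.
\bni
\item If $A$ is $T$-conjugate to $S-\tau S^\tT$, then $\cO(A)$ is Zariski dense in
$$T\cdot\{S'-\tau S'^{\,\tT}\mid S'\in\mathcal C(S)\}.$$
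\item If $A$ is neither of symmetric type nor of monomial type, then $\cO(A)$ is Zariski dense in $\cM(A)$.
\item If no three of the $\tau_i$ coincide, then $\cO(A)$ is Zariski dense in $\cM(A)$.
\ee
\end{theorem}
\begin{proof}
Take $A_0=A$. Proposition \ref{Prop: rigid} excludes the rigid case. Proposition \ref{Prop: mixed} excludes the mixed case under each of the three hypotheses. Note that $n\ge3$, since for $n=2$ the function $h_{12}$ is constant on the orbit. So the matrix in (iii) is not of symmetric type. The theorem now follows from Proposition \ref{Prop: flexible}.
\end{proof}

\begin{remark}\label{Rmk: tori}
Let $(r_1,\dots,r_n)$ be a monomial tuple. Its orbit lies in finitely many tori of monomial tuples, and all nonzero entries belong to one finitely generated subgroup of $\C^*$. By Laurent's theorem \cite{La84}, the closure of a subset of a finitely generated subgroup of a torus is a finite union of translates of subtori. This describes the orbit closures in the remaining case.
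\end{remark}

We call an upper unitriangular matrix \emph{connected} if the graph of its nonzero entries is connected. The group $\{\pm1\}^n\rtimes B_n$ acts on these matrices by sign changes and mutations.

\begin{corollary}\label{Cor: Stokes}
The orbit of a connected upper unitriangular matrix $S$ under $\{\pm1\}^n\rtimes B_n$ is finite or Zariski dense in $\mathcal C(S)$.
\end{corollary}
\begin{proof}
The matrix $A=S+S^\tT$ is irreducible. Two connected symmetric matrices that are $T$-conjugate differ by sign changes. So if $\cO(A)/T$ is finite, then the orbit of $S$ is finite.

Otherwise we apply Theorem \ref{Thm: main} (i). The closure of the orbit of $S$ is cut out by polynomials invariant under sign changes. These are polynomials in the cyclic products of $S+S^\tT$. Hence they vanish on $\mathcal C(S)$.
\end{proof}

\begin{corollary}\label{Cor: tame}
Let $N\ge2$, and let $g_1,\dots,g_n\in\GL_N(\C)$ satisfy $\rk(1-g_i)=1$ and generate an irreducible group. Assume that no three of the $\det g_i$ coincide. Then the pure braid group orbit of $(g_i)$ in the character variety is finite, or it is Zariski dense in the set of classes of irreducible tuples $(g_i')$ such that $g_i'$ is conjugate to $g_i$ and $g'_1\cdots g'_n$ is conjugate to $g_1\cdots g_n$.
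\end{corollary}
\begin{proof}
Write $g_i=1-v_i\otimes\ph_i$. Since the tuple is irreducible, it is the minimal realization of an irreducible matrix $A$, and its class is determined by $A$ modulo $T$.

Let $G\colon\C^n\to\C^N$ be the surjection sending the standard basis to the $v_i$. Put $F=U^{-1}\circ(\ph_1,\dots,\ph_n)$, which is injective. Then $1-c(A)=FG$ and $1-g_1\cdots g_n=GF$. The two products have the same Jordan blocks at nonzero eigenvalues, and $\rk(FG)^{j+1}=\rk(GF)^j$ for $j\ge0$. So the class of $g_1\cdots g_n$ determines that of $c(A)$. Hence each tuple $(g_i')$ as in the statement has its matrix in $\cM(A)$, with the same ordered $\tau$.

Suppose that the orbit is infinite. Then we are in the situation of Proposition \ref{Prop: flexible} (ii), and the part of $Z$ with this ordering is irreducible. The pure braid group has finite index in $B_n$, so its orbit, saturated by $T$, is dense in that part. Finally, traces of words in the $g_i$ are polynomials in the cyclic products of $A$, and these traces give coordinates on the character variety.
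\end{proof}

\section{Examples}\label{Sec: ex}

We give a simple test for density of the orbit of a Stokes matrix, and we show that the monomial exception occurs.

\begin{example}
Let $S$ be connected with $n\ge3$, and suppose that some $s_{ij}$ with $i<j$ is not of the form $2\cos\pi q$ with $q\in\Q$. We claim that the orbit of $S$ is Zariski dense in $\mathcal C(S)$.

Take $A=S+S^\tT$. By (M1) and (M2), we may assume that $\{i,j\}=\{1,2\}$ and that $\ph_3$ is nonzero on $P=\Span(v_1,v_2)$. The eigenvalues $\zeta^{\pm1}$ of $r_1r_2$ on $P$ satisfy $\zeta+\zeta^{-1}=s_{12}^2-2$, so they are not roots of unity. The vector $v_1$ is not an eigenvector. After $\sigma_1^{2m}$ we therefore have $h_{13}=(\alpha\zeta^m+\beta\zeta^{-m})^2$ with $(\alpha,\beta)\ne(0,0)$. So the orbit is infinite, and Corollary \ref{Cor: Stokes} applies.

For instance, the collection $(\mathcal O,\dots,\mathcal O(n-1))$ on $\mathbb P^{n-1}$ has $s_{ij}=\binom{n-1+j-i}{n-1}$, and $s_{12}=n\ge3$. Thus the Gram matrices of the exceptional collections obtained from it by mutations and shifts are Zariski dense in $\mathcal C(S)$. For $n=3$ this is the density of the integral points on the Markov surface $x^2+y^2+z^2=xyz$.
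\end{example}

\begin{example}
In $\GL_2(\C)$ take
$$g_j=\begin{pmatrix}0&t_j\\ t_j^{-1}&0\end{pmatrix}\quad(j=1,2,3),\qquad g_4=\begin{pmatrix}\tau&0\\0&1\end{pmatrix},$$
where $\tau\ne0,\pm1$ and $t_1/t_2$ is not a root of unity. The tuple is irreducible, and it is not of symmetric type because the determinants differ. The powers of $\sigma_1^2$ give infinitely many values of $\tr(g_2g_3)$, so the orbit is infinite.

The orbit consists of monomial tuples, whose classes form a family of dimension $2$. On the other hand, all five local monodromies are nonscalar, so the relative character variety has dimension $4$ at this point. Hence the monomial case cannot be omitted from Theorem \ref{Thm: main}, and the number three in Corollary \ref{Cor: tame} is sharp.
\end{example}

\end{document}
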